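# Free products of injective von Neumann algebras with respect to arbitrary states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a free product of injective von Neumann algebras with respect to faithful normal states, not all traces. When the states are almost periodic, we identify its diffuse part, with its state, as the free Araki–Woods factor determined by the point spectra. When some state is not almost periodic, we show that the diffuse part is not isomorphic to any free Araki–Woods factor. The second statement is left open only for products of exactly two algebras, one with an ergodic state and the other either with an ergodic state or of dimension two.

## Introduction.

Free products of injective von Neumann algebras are among the first examples in Voiculescu's free probability theory (see Voiculescu, Dykema and Nica [1992]). For traces they were computed in Dykema [1993]. For non-tracial states on finite dimensional and certain other algebras, Dykema [1997] obtained a type III factor with centralizer $L(\mathbf F_\infty)$, possibly together with a finite dimensional summand. He asked (Questions 9.1 and 9.3) whether the factors arising from finite dimensional or hyperfinite algebras are classified by their modular invariants.

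The natural models are the free Araki–Woods factors of Shlyakhtenko [1997]. There is one almost periodic such factor $T_\Gamma$ for each countable subgroup $\Gamma\ne\{1\}$ of $\mathbf R_+^*$. After work of Houdayer [2007] and Ueda [2016], Hartglass and Nelson [2021] identified Dykema's factors with the $T_\Gamma$ for finite dimensional algebras. Among injective algebras, their theorem extends to direct sums of type I factors and infinite tensor products of finite dimensional algebras with product states.

We treat all injective algebras and all states. Throughout,

$$(M,\phi)=\mathop{*}_{\iota\in I}(A_\iota,\phi_\iota),\tag{1}$$

where $I$ is finite or countable, $|I|\ge2$, each $A_\iota\neq\mathbf C$ is injective with separable predual, and the $\phi_\iota$ are faithful normal states, not all traces. By Ueda [2011a], $M=M_0\oplus D$, where $M_0$ is a full type III factor and $D$ is an explicit finite dimensional algebra, possibly zero. Let $1_0$ be the unit of $M_0$, and let $\phi_0$ be the normalized restriction of $\phi$ to $M_0$.

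**Theorem 1.** *Suppose every $\phi_\iota$ is almost periodic, and let $\Gamma$ be the group generated by the point spectra of the $\Delta_{\phi_\iota}$. Then $(M_0,\phi_0)$ is isomorphic to $T_\Gamma$ with its free quasi-free state.*

By Ueda [2011b, Corollaries 2.3 and 3.3], $M_0$ has an almost periodic state only if all the $\phi_\iota$ are almost periodic, and then $\mathrm{Sd}(M_0)=\Gamma$. So Dykema's two questions have affirmative answers for all hyperfinite algebras.

**Corollary 2.** *If $M_0$ has an almost periodic state, then it is isomorphic to $T_{\mathrm{Sd}(M_0)}$. In particular, for $0<\lambda<1$, all type III$_\lambda$ factors $M_0$ arising from (1) are isomorphic.*

The second theorem is a converse. A state is *ergodic* if its centralizer is $\mathbf C$.

**Theorem 3.** *Suppose some $\phi_\iota$ is not almost periodic. Exclude the case in which $|I|=2$, one state is ergodic, and the other is either ergodic or a state on $\mathbf C\oplus\mathbf C$. Then $M_0$ is not isomorphic, even as a von Neumann algebra, to any free Araki–Woods factor.*

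Thus, outside the excluded case, and in particular whenever $|I|\geq3$, the factor $M_0$ is a free Araki–Woods factor if and only if all the states are almost periodic. We have not been able to decide the excluded case.

For example, let $A$ be any injective III$_0$ factor with an almost periodic state. Then $A*(\mathbf C\oplus\mathbf C)$ is some $T_\Gamma$, whether or not $A$ is an infinite tensor product. On the other hand, let $\chi$ be an ergodic state on the injective III$_1$ factor $R_\infty$ (Herman and Takesaki [1970]). Then none of

$$M_2(\mathbf C)*(R_\infty,\chi),\qquad L(\mathbf Z)*(R_\infty,\chi),\qquad (R_\infty,\chi)^{*3}\tag{2}$$

is a free Araki–Woods factor, whatever the faithful state on $M_2(\mathbf C)$.

Boutonnet and Houdayer [2016] showed that an injective subalgebra invariant under the modular group of a free quasi-free state is almost periodic. This rules out *state preserving* isomorphisms in Theorem 3, including in the excluded case. The rigidity results of Houdayer, Shlyakhtenko and Vaes [2019] pass from isomorphisms of algebras to isomorphisms of states when the centralizer is not injective. The centralizers in (2) are injective, and the last one is trivial, so another method is needed.

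That method is modelled on a fact about free groups. If $d\ne1$, a $d$-invariant probability measure on the boundary of the Cayley tree lives on the two fixed points of $d$. Hence there cannot be three mutually singular ones. In our setting the modular group of $\phi_0$ replaces $d$, and the Toeplitz algebra replaces the boundary. Injectivity of the $A_\iota$ provides invariant states, and freeness makes them mutually singular. The excluded case is the one in which two fixed points leave enough room.

The dynamics of $d$ is replaced by a version of the free Cotlar identity of Mei and Ricard [2017]. The use of boundaries and central states goes back to Ozawa [2006] and Boutonnet and Carderi [2015]. The conclusion resembles the Peterson–Thom property of free group factors, whose proof relies on random matrices (see Hayes [2022]); none are used here.

Theorem 1 is proved in §§1–2 and Theorem 3 in §§3–5. Questions are in §6.

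**Notation.** We write $\cong$ for state preserving isomorphism. Corners carry normalized states, and $\|x\|_\phi=\phi(x^*x)^{1/2}$. Put

$$A(\gamma)=\{x\in A\mid\sigma^\phi_t(x)=\gamma^{it}x\ \text{ for all }t\},\qquad A_\phi=A(1).$$

Elements $x\in A(\gamma)$ are *homogeneous of degree* $\gamma$, and satisfy $\phi(xx^*)=\gamma\phi(x^*x)$. The homogeneous elements generate a subalgebra $A^{\rm ap}$, which equals $A$ exactly when $\phi$ is almost periodic. A subalgebra $Q$ is *modular* if it is $\sigma^\phi$-invariant, and then $E_Q$ denotes the $\phi$-preserving expectation onto it. Finite dimensional modular subalgebras have homogeneous matrix units.

## 1. Finite dimensional approximation of almost periodic states.

In this section $A$ is injective with separable predual and $\phi$ is almost periodic. For states on $R_\infty$ with factorial centralizer, Proposition 1.3 follows from Hartglass and Nelson [2024]. The passage from local to global approximation follows Popa [1986].

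**Lemma 1.1.** *Let $a\in A(\gamma)$ with $\gamma\ne1$. Every nonzero projection $r\in A_\phi$ dominates a nonzero projection $r'\in A_\phi$ with $r'ar'=0$.*

*Proof.* If $rar\neq0$, its left and right supports lie in $rA_\phi r$ and have different values under $\phi$. One of them, say $s$, therefore differs from $r$. Take $r'=r-s$. ∎

**Lemma 1.2.** *Let $C\subseteq A_\phi$ be a finite dimensional abelian unital subalgebra, $X$ a finite set of homogeneous elements, and $\epsilon>0$. There is a modular matrix subalgebra $Q$, with unit $q\ne0$ commuting with $C$, such that $Cq\subseteq Q$ and*

$$\sum_{x\in X}\operatorname{dist}_\phi(xq,Q)^2\le\epsilon\,\phi(q).$$

*Proof.* Let $F\subset\mathbf R_+^*$ be a finite set, and put

$$P=\sum_{\gamma,\gamma'\in F}A(\gamma/\gamma')\otimes e_{\gamma,\gamma'}\subseteq A\otimes B(\ell^2F).$$

This is the centralizer of $\phi\otimes\mathrm{Tr}(\rho^{-1}\,\cdot)$, where $\rho=\sum\gamma e_{\gamma,\gamma}$, so it is finite and injective. By Connes [1976] it is hyperfinite. As usual, the approximating finite dimensional algebras can be chosen to contain a given finite partition of unity.

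Let $\omega=\phi\otimes\mathrm{Tr}$. For $x\in X$ of degree $\lambda$ put $\tilde x=\sum_{\gamma\in F\cap\lambda^{-1}F}x\otimes e_{\lambda\gamma,\gamma}\in P$. Given $\delta>0$, choose a finite dimensional $P_0\subseteq P$ containing $C\otimes\ell^\infty(F)$, and $y_x\in P_0$ with $\|\tilde x-y_x\|_\omega^2\le\delta$. We may discard all entries of $y_x$ other than the $(\lambda\gamma,\gamma)$ entries.

Choose matrix units $f_{ij}$ for the simple summands of $P_0$, with each $f_{ii}$ under a minimal projection of $C\otimes\ell^\infty(F)$. Then $f_{ij}=w_{ij}\otimes e_{\gamma_i,\gamma_j}$ with $w_{ij}\in A(\gamma_i/\gamma_j)$.

Fix a summand $b$ and an index $o$ in it, and write $w_i=w_{io}$. For $i\neq j$, the element $w_i^*w_j$ is zero if $\gamma_i=\gamma_j$, and has degree different from $1$ otherwise. By Lemma 1.1 and maximality, $w_{oo}=\sum_kr_k$ for projections $r_k\in A_\phi$ with $r_kw_i^*w_jr_k=\delta_{ij}r_k$.

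The elements $w_ir_kw_j^*$ are thus matrix units for a modular algebra $Q_{b,k}$. Its unit is $q_{b,k}=\sum_ip_{i,k}$, where $p_{i,k}=w_ir_kw_i^*$. Each $p_{i,k}$ lies under a minimal projection of $C$, which gives the required compatibility with $C$. Moreover

$$\sum_{b,k}\phi(q_{b,k})=\sum_{b,i}\phi(w_{ii})=|F|.$$

Write $y_xf_{ii}=\sum_jc_{ji}f_{ji}$ and $d_i=xw_{ii}-\sum_jc_{ji}w_{ji}$. Then

$$xq_{b,k}-\sum_{i,j}c_{ji}\,w_jr_kw_i^*=\sum_id_ip_{i,k}.$$

The $p_{i,k}$ lie in $A_\phi$, are orthogonal for fixed $k$, and satisfy $\sum_kp_{i,k}=w_{ii}$. Consequently

$$\sum_{b,k}\operatorname{dist}_\phi(xq_{b,k},Q_{b,k})^2\le\sum_{b,i}\|d_i\|_\phi^2=\|\tilde x-y_x\|_\omega^2+|F\setminus\lambda^{-1}F|\,\|x\|_\phi^2.$$

Take $F$ to be a Følner set for the degrees occurring in $X$, and take $\delta$ small. The sum of the right sides over $X$ is then at most $\epsilon|F|$, so some $Q_{b,k}$ works. ∎

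**Proposition 1.3.** *The algebra $A$ is generated by an increasing sequence of finite dimensional unital modular subalgebras.*

*Proof.* Let $C,X,\epsilon$ be as above, with $X=X^*$. By transfinite recursion we obtain orthogonal projections $q_n$ with sum $1$, and algebras $Q_n$. At stage $n$, apply Lemma 1.2 to the compressions of $A$, $C$ and $X$ by $1-\sum_{m<n}q_m$. For $x\in X$ of degree $\lambda$,

$$\sum_n\operatorname{dist}_\phi(q_nxq_n,Q_n)^2+\sum_{m>n}\|q_mxq_n\|_\phi^2\le\epsilon.$$

Since $\|q_mxq_n\|_\phi^2=\lambda^{-1}\|q_nx^*q_m\|_\phi^2$, the squared distance from $x$ to $\bigoplus Q_n$ is at most $(1+\lambda^{-1})\epsilon$. Keep finitely many $Q_n$, and use $C$ on the remaining corner. This gives a finite dimensional modular algebra containing $C$ and approximating $X$ as closely as we wish.

Now let $Q$ be any finite dimensional unital modular subalgebra, with homogeneous matrix units $e^b_{ij}$, and let $p=\sum_be^b_{11}$. Apply the preceding paragraph in $pAp$, with $C=\operatorname{span}\{e_{11}^b\}$, to the elements $e^b_{1i}xe^c_{j1}$. Call the resulting algebra $R$. The span of the spaces $e^b_{i1}Re^c_{1j}$ is a finite dimensional modular algebra containing $Q$ and approximating $X$. Iterate along a total sequence of homogeneous elements. ∎

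## 2. Free products with respect to almost periodic states.

An almost periodic state is *extremal* if its centralizer is a factor. We use the following known facts. All corners are taken by projections in the centralizer.

(a) Let $\phi$ be extremal on $Y$, with point spectrum $\Gamma\ne\{1\}$. Then $\Gamma$ is a group and $Y_\phi$ is a II$_1$ factor. Projections $h,k\in Y_\phi$ with $\phi(k)/\phi(h)=\gamma\in\Gamma$ are the initial and final projections of a partial isometry in $Y(\gamma)$ (Dykema [1997, §4]). In Theorem 1, $\phi_0$ is extremal with point spectrum $\Gamma$ (Ueda [2011b, Theorem 2.2 and Corollary 2.3]).

(b) The state of $T_\Gamma$ is extremal with point spectrum $\Gamma$. Every nonzero corner of $T_\Gamma$, and every countable free power of it, is $\cong T_\Gamma$. Also $T_\Gamma*E\cong T_\Gamma$ if $E$ is $L(\mathbf Z)$, $L(\mathbf F_\infty)$, or finite dimensional with point spectrum in $\Gamma$. If the point spectrum of a state on $B(\ell^2)$ generates $\Gamma$, then $B(\ell^2)*L(\mathbf F_\infty)\cong T_\Gamma$. Finally, Theorem 1 holds for two finite dimensional algebras. (Shlyakhtenko [1997]; Hartglass and Nelson [2021].)

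(c) Let $A=(C\bar\otimes B(K))\oplus E$, with a product state on the first summand, and let $h$ be a minimal projection of $B(K)$ in the centralizer. Then $h(A*B)h$ is freely generated by $Ch$ and $h\big((B(K)\oplus E)*B\big)h$. (Dykema [1997, Proposition 5.2]; for infinite dimensional $K$, see Hartglass and Nelson [2021, §1].)

(d) Let $Q\subset R$ be a modular inclusion of finite dimensional algebras that merges two simple summands into one. Let $v\in R$ be a homogeneous matrix unit from a minimal projection $h$ of the first summand to one of the second. Suppose $Q*B$ contains a homogeneous partial isometry with the same initial and final projections as $v$. Then $h(R*B)h$ is freely generated by $h(Q*B)h$ and a copy of $L(\mathbf Z)$. (Dykema [1997, Lemma 5.4].)

**Lemma 2.1.** *Let $Y$ be as in* (a), *let $h\in Y_\phi$ be a nonzero projection, and let $Z=hYh*C$. There is a homogeneous isometry $w\in Y$, with $k=ww^*\le h$, such that $kZk$ is freely generated by $wYw^*$ and a corner of $B(\ell^2)*C$. Here $B(\ell^2)$ carries a state whose point spectrum generates $\Gamma$.*

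*Proof.* Since $\Gamma$ contains arbitrarily small numbers, there is a sequence $\gamma_i\in\Gamma$ with sum $\phi(h)$ whose ratios generate $\Gamma$. To find one, first choose small pairs realizing every ratio, then fill the remainder greedily. By (a) there are isometries $w_i\in Y(\gamma_i)$ with $\sum w_iw_i^*=h$. The matrix units $w_iw_j^*$ identify $hYh$ with $w_1Yw_1^*\bar\otimes B(\ell^2)$, carrying a product state. Apply (c) with $w=w_1$. ∎

**Proposition 2.2.** *Let $A$ be injective with separable predual, with an almost periodic state whose point spectrum lies in $\Gamma$. Then $A*T_\Gamma\cong T_\Gamma$.*

*Proof.* Take $\mathbf C=Q_0\subseteq Q_1\subseteq\cdots$ from Proposition 1.3. We may assume that each step either splits a summand $M_k(\mathbf C)$ into $\mathbf C^2\otimes M_k(\mathbf C)$ or merges two summands. Indeed, given $Q\subseteq R$, first adjoin a maximal abelian subalgebra of $Q'\cap R$ contained in the centralizer. After that, only merges are needed.

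Put $N_n=Q_n*T_\Gamma$, and suppose $N_n\cong T_\Gamma$. By (c), or by (d) and (a), there is a projection $h$ in the centralizer of $N_n$ with

$$hN_{n+1}h=hN_nh*C,\qquad C=\mathbf C^2\text{ or }L(\mathbf Z).$$

By (b) this algebra is $\cong T_\Gamma$. Apply Lemma 2.1 and conjugate by $w$. We obtain $N_{n+1}\cong T_\Gamma$, and $N_{n+1}=N_n*C_n$ for a subalgebra $C_n$. In particular $T_\Gamma*C_n\cong T_\Gamma$. Hence

$$A*T_\Gamma\cong T_\Gamma*C_0*C_1*\cdots\cong\mathop{*}_{n\geq0}(T_\Gamma*C_n)\cong T_\Gamma.\qquad∎$$

*Proof of Theorem 1.* By Proposition 2.2 and (b), $M*T_\Gamma\cong T_\Gamma$. If $D\ne0$, then (c) and (b) show that the corner of $M*T_\Gamma$ by $1_0$ is $M_0*T_\Gamma$. In either case,

$$M_0*T_\Gamma\cong T_\Gamma.\tag{3}$$

It remains to prove $M_0\cong M_0*T_\Gamma$. As in Houdayer [2007], we use amalgamation. For modular inclusions $Q\subseteq X\subseteq Y$ and $Q\subseteq A$, and a unitary $u\in Y_\phi$, one has

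$$A*_QY=(A*_QX)*_XY,\qquad A*_QY=uAu^**_{uQu^*}Y.\tag{4}$$

Say $\phi_1$ is not a trace, and let $B$ be the free product of the remaining algebras. By Proposition 1.3, choose finite dimensional modular $Q_1\subseteq A_1$ and $Q_2\subseteq B$, with $\phi|_{Q_1}$ non-tracial and $Q_2\neq\mathbf C$. Put $N=Q_1*Q_2$. By (4),

$$M=(A_1*_{Q_1}N)*_{Q_2}B.$$

By (b), $N=Np\oplus D_0$ for a central projection $p$, with $Np\cong T_{\Gamma_0}$ and $D_0$ finite dimensional. Write $Np=Y*L$, with $Y\cong T_{\Gamma_0}$ and $L\cong L(\mathbf F_\infty)$, and put $N^\flat=Y\oplus D_0$.

By (a), $Y$ contains homogeneous matrix units with the same weights as those of $Q_ip$. The centralizer of $Np$ is a factor, so the two systems are conjugate in it. Thus there are unitaries $u_i\in N_\phi$ with $u_iQ_iu_i^*\subseteq N^\flat$.

Let $M^\flat$ be generated by $u_1A_1u_1^*$, $N^\flat$ and $u_2Bu_2^*$. Repeated use of (4) gives

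$$M=M^\flat*_{N^\flat}N=M^\flat*_{W^*(p)}\big(L\oplus\mathbf C(1-p)\big).$$

Therefore $pMp=pM^\flat p*L$, and so $pMp\cong pMp*L(\mathbf F_\infty)$. Since $Np$ is diffuse, $p\le1_0$.

Apply Lemma 2.1 to $M_0$, with $h=p$ and $C=L(\mathbf F_\infty)$. By (b), the resulting corner $kZk$ is $\cong M_0*T_\Gamma$. The isomorphism $Z\cong pMp$ carries $k$ to a projection in the centralizer of $M_0$ of the same weight as $k$. So by (a) this corner is also $\cong M_0$. Together with (3), this proves the theorem. ∎

## 3. A Cotlar identity in the continuous core.

Let $(N,\psi)$ be a free Araki–Woods factor with its free quasi-free state. It acts on the full Fock space $\mathcal F$ over a separable Hilbert space $H$, with vacuum $\Omega$ and modular operator $\Delta$. The group $\Delta^{it}$ acts diagonally on tensors; call its restriction to tensors $U_t$.

A *word* is an elementary tensor $\eta=\xi_1\otimes\cdots\otimes\xi_n$ whose letters have compact spectrum for $U$. Write $|\eta|=n$, write $\eta_{\le k}$ and $\eta_{>k}$ for its initial and final parts, and put $\ell(\eta)=\ell(\xi_1)\cdots\ell(\xi_n)$, a product of creation operators. The Tomita involution takes $\eta$ to the word $\eta^\sharp=\xi_n^\sharp\otimes\cdots\otimes\xi_1^\sharp$. The Wick product

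$$W(\eta)=\sum_{k=0}^n\ell(\eta_{\le k})\,\ell\big((\eta_{>k})^\sharp\big)^*\tag{5}$$

belongs to $N$, and satisfies $W(\eta)\Omega=\eta$ and $W(\eta)^*=W(\eta^\sharp)$. The Wick products span a σ-weakly dense $*$-subalgebra $\mathcal A$ (see Houdayer and Ricard [2011]).

Let $\mathcal T_0$ be the $*$-algebra generated by the $\ell(\eta)$. Its norm closure $\mathcal T$ is a Cuntz–Toeplitz algebra, hence nuclear. By (5) and induction, $\mathcal T_0$ is spanned by the operators $x\ell(\beta)^*$ with $x\in\mathcal A$, and also by their adjoints.

Let $\tilde N=N\rtimes_{\sigma^\psi}\mathbf R$, with trace $\mathrm{Tr}$ and implementing unitaries $\lambda_t$, and let $\mathcal B=\{\lambda_t\}''$. Identify $\mathcal H=L^2(\tilde N)$ with $\mathcal F\otimes L^2(\mathcal B)$ by $xb\mapsto x\Omega\otimes b$. Then $N$, and more generally $B(\mathcal F)$, acts on the first leg, while $\lambda_t$ acts as $\Delta^{it}\otimes\lambda_t$. Checking first on $b=\lambda_t$, we get

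$$\ell(\beta)^*b\,\ell(\alpha)=E_{\mathcal B}\big(W(\beta)^*b\,W(\alpha)\big)\qquad(b\in\mathcal B,\ |\alpha|=|\beta|).\tag{6}$$

Let $e$ be the projection onto $\Omega\otimes L^2(\mathcal B)$. Let $J$ be the canonical conjugation of $\mathcal H$, and put $T^\circ=JT^*J$. For $x\in\tilde N$, the operator $x^\circ$ is right multiplication by $x$. We write $T[a]$ for $T$ applied to the vector $a$, to distinguish it from the operator product $Ta$.

Let $\mathcal D$ be the algebra generated by $\mathcal T_0$ and $\mathcal T_0^\circ$. Let $\mathcal J$ be the left ideal of $B(\mathcal H)$ generated by the operators $exy^\circ$ with $x,y\in\mathcal A$.

**Lemma 3.1.** *We have $e\mathcal D\subseteq\mathcal J$ and $[\mathcal T_0,\mathcal T_0^\circ]\,\mathcal D\subseteq\mathcal J$.*

*Proof.* The conjugation $J$ preserves tensor degree. For letters $\xi,\xi'$, the component of degree two in $[W(\xi),JW(\xi')J]=0$ says that $\ell(\xi)$ commutes with $J\ell(\xi')J$. It follows that $[\ell(\xi)^*,J\ell(\xi')J]$ vanishes on the range of every creation operator, hence on $(1-e)\mathcal H$. Taking adjoints and conjugating by $J$, we see that every commutator of a left generator with a right generator has the form $Ye$. So the second inclusion follows from the first.

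For the first, use induction on the length of a monomial $G$ in the generators. By the inductive hypothesis, left and right generators in $eG$ may be interchanged modulo $\mathcal J$. Thus $eG\equiv eST^\circ$ with $S,T\in\mathcal T_0$. Now $eS=ex$, where $x=W(S^*\Omega)^*\in\mathcal A$ involves no longer monomials than $S$. Likewise $eT^\circ=ey^\circ$ with $y\in\mathcal A$. Hence $eG\equiv exT^\circ\equiv eT^\circ x=exy^\circ$. ∎

**Lemma 3.2.** *Let $S,T\in\mathcal T_0$. There are $Z\in ST^\circ+\mathcal J$, and finitely many $K_m,K'_m\in\mathcal J$ and $R_m,R_m'\in\mathcal T_0$, such that*

$$SaT=S[a]\cdot T+S\cdot T^\circ[a]-Z[a]+\sum_mK_m[a]\cdot R_m+\sum_mR'_m\cdot K'_m[a]\tag{7}$$

*whenever $a=W(\eta)b$ with $b\in\mathcal B\cap\mathcal H$. All vectors on the right belong to $\tilde N$ and are regarded as operators.*

*Proof.* First take $S=\ell(\beta)^*$ and $T=\ell(\alpha)$, with $|\beta|=j$, $|\alpha|=i$ and $|\eta|=n$. By (5), $SaT=\sum_{k=0}^nt_k$, where

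$$t_k=\ell(\beta)^*\ell(\eta_{\le k})\,\ell\big((\eta_{>k})^\sharp\big)^*\,b\,\ell(\alpha).$$

We have $S[a]=\langle\eta_{\le j},\beta\rangle W(\eta_{>j})b$, or $0$ if $n<j$. Similarly

$$T^\circ[a]=W(\eta_{\le n-i})\,b',\qquad b'=\ell\big((\eta_{>n-i})^\sharp\big)^*b\,\ell(\alpha)\in\mathcal B,$$

or $0$ if $n<i$. To verify this, apply $\ell(\alpha)^*$ to the vector $a^*g=b^*\ell(\eta^\sharp)[g]$, where $g\in\mathcal B$ is a finite projection, and let $g$ increase to $1$. Using (5) again,

$$S[a]\cdot T=\sum_{k\ge j}t_k,\qquad S\cdot T^\circ[a]=\sum_{k\le n-i}t_k,\qquad(ST^\circ)[a]=\sum_{j\le k\le n-i}t_k.$$

With $Z=ST^\circ$, inclusion–exclusion leaves only the terms with $n-i<k<j$. Their sum is

$$\sum_{k<j,\ l<i}\ell(\beta_{>k})^*\,b_{kl}\,\ell(\alpha_{>l}),\qquad b_{kl}=\big(e\,\ell(\beta_{\le k})^*\ell(\alpha_{\le l})^\circ\big)[a]\in\mathcal B.$$

Here $b_{kl}=0$ unless $k+l=n$. In each term, use (6) to contract letters until one of the two outer words is empty. This applies a fixed bounded operator to the vector $b_{kl}$. By Lemma 3.1, the terms now have the form required in (7).

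For $S=x\ell(\beta)^*$ and $T=\ell(\alpha)y$ with $x,y\in\mathcal A$, multiply the identity on the left by $x$ and on the right by $y$. Then $Z=xy^\circ\ell(\beta)^*\ell(\alpha)^\circ$, which is congruent to $ST^\circ$ by Lemma 3.1. The general case follows by bilinearity. ∎

Suppose $\omega$ is a positive functional on $B(\mathcal H)$ with $\omega|_{\tilde N}\le\mathrm{Tr}(p\,\cdot)$, where $p$ is a finite projection. For $c\in\tilde N\cap\mathcal H$ and $R\in B(\mathcal H)$, Cauchy–Schwarz gives

$$|\omega(cR)|,\ |\omega(Rc)|\le\mathrm{Tr}(p)^{1/2}\|R\|\,\|c\|_2.\tag{8}$$

We use (8) to define these expressions for all $c\in\mathcal H$.

**Lemma 3.3.** *Suppose $\omega|_{\tilde N}=\mathrm{Tr}(p\,\cdot)$. If (7) is multiplied on the right by $u\in\tilde N$ and $\omega$ is applied, the resulting equality holds for every $a\in\tilde N\cap\mathcal H$.*

*Proof.* First consider a normal functional satisfying only the inequality $\omega|_{\tilde N}\le\mathrm{Tr}(p\,\cdot)$. The left side is σ-weakly continuous in $a$, and the right side is $L^2$-continuous. Approximate $a$ by $ag$, with $g\in\mathcal B$ a finite projection. Then approximate $ag$ by $a_ng$, where $a_n\in\operatorname{span}\{\mathcal A\lambda_t\}$ is bounded and converges strongly to $a$. Lemma 3.2 gives the equality.

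It now suffices, by the uniformity of (8), to write the given $\omega$ as a weak$^*$ limit of such normal functionals. By convexity it is a weak$^*$ limit of normal positive functionals $\omega_n$, supported under $p$, whose densities $h_n$ on $\tilde N$ satisfy $\|h_n-p\|_1\to0$. Put $c_n=\max(h_n,1)^{-1/2}$. Then $\omega_n(c_n\cdot c_n)$ has density at most $p$. It has the same limit, because $\omega_n((1-c_n)^2)\le\|h_n-p\|_1$. ∎

## 4. Invariant states on the Toeplitz algebra.

In this section $\phi$ is any faithful normal state on $N$. Put

$$u_t=[D\phi:D\psi]_t,\qquad V_t=u_t\Delta^{it},\qquad\mu_t=u_t\lambda_t=V_t\otimes\lambda_t.$$

The algebra $L_\phi=\{\mu_t\}''$ commutes with $N_\phi$, and $\mathrm{Tr}(bx)=\mathrm{Tr}(b)\phi(x)$ for integrable $b\in L_\phi$ and $x\in N$.

Call a partial isometry $v\in N$ an *intertwiner* if $u_t\sigma_t^\psi(v)=\gamma^{it}v$ for some $\gamma>0$ and all $t$. Let $z$ be the supremum of the range projections of the intertwiners. Then $z$ is central in $N_\phi$. By uniqueness of polar decomposition in the standard form, the partial isometry of any eigenvector of $V$ is an intertwiner. So $V$ has continuous spectrum on $(1-z)\mathcal F$.

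Choose $t_0>0$ with $\gamma^{it_0}\ne1$ for every eigenvalue $\gamma\ne1$ of $\Delta_\phi$. The fixed point algebra of $\sigma^\phi_{t_0}$ is then $N_\phi$. Let $\mathbf m_t$ denote the limit, along a fixed free ultrafilter, of averages over $t\in\{-nt_0,\dots,nt_0\}$. Define, as a weak operator limit,

$$\Lambda(T)=\mathbf m_t\,(1-z)V_t^*TV_t(1-z),\qquad T\in B(\mathcal F).$$

This map is completely positive and $N_\phi$-bimodular, and equals $(1-z)E_{N_\phi}$ on $N$.

**Lemma 4.1.** *For $K\in\mathcal J$ and $\xi\in\mathcal H$ we have $\mathbf m_t\|K\mu_t(1-z)\xi\|=0$. Moreover $\Lambda(\mathcal T)\subseteq N_\phi$.*

*Proof.* Since $y^\circ$ commutes with $\tilde N$, we may take $K=ex$ and $\xi=\xi_0\otimes g$. The norm is then $|\langle V_t(1-z)\xi_0,x^*\Omega\rangle|\,\|g\|_2$. Its mean is zero by Wiener's theorem.

For $T\in\mathcal T_0$ and $y\in\mathcal A$, this and Lemma 3.1 show that $\Lambda(T)\otimes1$ commutes with $y^\circ$. It also commutes with $\mathcal B^\circ$, so it lies in $\tilde N$. The dual action is implemented on the second leg, so $\Lambda(T)\in N$. Finally, $\Lambda(T)$ commutes with $V_{t_0}$. ∎

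Let $q\le1-z$ be a projection in $N_\phi$. A positive functional $\omega$ on $B(\mathcal H)$ is *$q$-admissible* if it is invariant under every $\operatorname{Ad}\mu_t$ and

$$\omega|_{\tilde N}=\mathrm{Tr}(p_0q\,\cdot)/\mathrm{Tr}(p_0)$$

for some nonzero finite projection $p_0\in L_\phi$. In that case $\omega|_N=\phi(q\,\cdot)$. Define $E_\omega(T)\in L^2(qN_\phi q,\phi)$ by

$$\langle E_\omega(T),y\rangle_\phi=\omega(y^*T)\qquad(y\in qN_\phi q).$$

Note that $\|E_\omega(T)\|_\phi^2\le\omega(T^*T)$. The next inequality expresses that there are at most two fixed points.

**Proposition 4.2.** *If $\omega$ is $q$-admissible and $T\in\mathcal T$ is positive, then*

$$\|E_\omega(T)\|_\phi^2\le2\operatorname{Re}\,\langle E_\omega(T),\,q\Lambda(T)q\rangle_\phi.\tag{9}$$

*Proof.* We may assume $T=S^*S$ with $S\in\mathcal T_0$. Put $p=p_0q$, $a_t=p\mu_t$ and $L=q\Lambda(T)q$. Then $a_t^*=a_{-t}$, and $\omega(Ra_t^*)=\omega(a_t^*R)$ for all $R$.

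Apply Lemma 3.3 to a multiple of $\omega$, with both operators equal to $T$, with $a=a_t$ and with $u=a_t^*$. Then take the mean. The terms containing $K_m$ or $K_m'$ disappear, by (8) and Lemma 4.1. We evaluate the others.

The first term on the right is $\omega(a_t^*T[a_t]\cdot T)$. The vectors $a_t^*T[a_t]=(p\mu_t^*T\mu_t)[p]$ have weak mean $p_0L$. So this term has mean $\omega(LT)$.

For the second term, $T^\circ[a_t]\,a_t^*=(a_{-t}^*T[a_{-t}])^*$. Since the mean is symmetric, this term has mean $\omega(TL)$.

The third term is $-\langle Z[a_t],a_t\rangle/\mathrm{Tr}(p_0)$. By Lemma 3.1,

$$Z\equiv TT^\circ\equiv(JSJS)^*(JSJS)\pmod{\mathcal J}.$$

So its mean is at most zero. Altogether,

$$\mathbf m_t\,\omega(Ta_tTa_t^*)\le2\operatorname{Re}\,\omega(LT).$$

Let $\zeta$ be the GNS vector of $\omega$, and let $\hat V_t$ be the unitary induced by $\operatorname{Ad}\mu_t$. Then $\omega(Ta_tTa_t^*)=\langle\hat V_t\,pT\zeta,pT\zeta\rangle$. Its mean is the squared norm of the projection of $pT\zeta$ onto the vectors fixed by $\hat V_{t_0}$. These include $y\zeta=py\zeta$ for every $y\in qN_\phi q$. So the mean is at least $\|E_\omega(T)\|_\phi^2$. ∎

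Nuclearity lets us move this inequality to another representation.

**Proposition 4.3.** *Suppose $N=M1_0$ is a direct summand of a von Neumann algebra $M\subseteq B(\mathcal K)$. Let $\Theta$ be a completely positive map on $B(\mathcal F)$, with values in a von Neumann algebra, which is normal on $N$. One can associate to each such $\Theta$ a completely positive map $\Theta'$ on $B(\mathcal K)$, with values in the σ-weak closure of $\Theta(\mathcal T)$, so that:*

(i) *the assignment extends linearly, commutes with composition by normal maps, and satisfies $\Theta'(x)=\Theta(x1_0)$ for $x\in M$;*

(ii) *$\Theta(x1_0\,\cdot\,y1_0)'=\Theta'(x\,\cdot\,y)$ for $x,y\in M$;*

(iii) *if $\omega$ is $q$-admissible, then (9) holds for $\omega'$, $\Lambda'$ and every positive $T\in B(\mathcal K)$.*

*Proof.* The algebra $N$ is a central summand of $C^*(\mathcal A)^{**}\subseteq\mathcal T^{**}$. Let $j:N\to\mathcal T^{**}$ be the resulting embedding. Since $\mathcal T$ is nuclear, $j(1)\mathcal T^{**}j(1)$ is injective (Choi and Effros [1977]). Extend $x\mapsto j(x1_0)$ to a unital completely positive map

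$$\Phi:B(\mathcal K)\to j(1)\mathcal T^{**}j(1).$$

It is automatically $M$-bimodular. Let $\tilde\Theta$ be the normal extension of $\Theta|_{\mathcal T}$ to $\mathcal T^{**}$, and put $\Theta'=\tilde\Theta\circ\Phi$.

Given $x,y\in N$, take bounded nets in $C^*(\mathcal A)$ converging $*$-strongly to $j(x)$ and $j(y)$. They also converge $*$-strongly to $x$ and $y$ in $N$. Cauchy–Schwarz and normality of $\Theta|_N$ give

$$\tilde\Theta\big(j(x)Tj(y)\big)=\Theta(xTy)\qquad(T\in\mathcal T).$$

This proves (i) and (ii).

The extensions of $E_\omega$ and $\Lambda$ to $\mathcal T^{**}$ are continuous, on bounded sets, from the strong topology to $\|\cdot\|_\phi$. By Kaplansky's theorem, (9) holds for all positive elements of $\mathcal T^{**}$. By (ii), the extension of $E_\omega$ takes $\Phi(T)$ to $E_{\omega'}(T)$. This proves (iii). ∎

In particular, $\Lambda'$ is an $N_\phi$-bimodular map into $N_\phi$. For $q$-admissible $\omega$ and $T\geq0$,

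$$q\Lambda'(T)q=0\quad\Longrightarrow\quad\omega'(T)=0.\tag{10}$$

We also need to control $z$. The following lemma is a version, for corners, of the theorem of Boutonnet and Houdayer [2016].

**Lemma 4.4.** *Let $A\subseteq N$ be an injective unital $\sigma^\phi$-invariant subalgebra. If $x\in A$ and $E_{A^{\rm ap}}(x)=0$, then $zxz=0$.*

*Proof.* Extend $E_A$ to a conditional expectation $\Theta:B(\mathcal F)\to A$. Averaging with an invariant mean, we may assume $\Theta\circ\operatorname{Ad}V_t=\sigma_t^\phi\circ\Theta$. For an intertwiner $v$, the functional $\phi\circ\Theta(v\cdot v^*)$ is then invariant under $\operatorname{Ad}\Delta^{it}$.

Let $\eta$ be a word with at least one letter in the continuous spectral subspace of $U$. Suitable finite averages of the operators $\ell(U_t\eta)\ell(U_t\eta)^*$ have arbitrarily small norm. Hence $\Theta(v\ell(\eta)\ell(\eta)^*v^*)=0$, and so $\Theta(v\ell(\eta)R)=0$ for all $R$.

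In each term of (5), that letter occurs in either the creation part or the annihilation part. Therefore $E_A(vW(\eta)v'^*)=0$ for any intertwiners $v,v'$. These Wick products span a σ-weakly dense subspace of the kernel of the $\psi$-preserving expectation onto the $\psi$-almost periodic part of $N$.

The element $y=v^*xv'$ lies in that kernel, because $\sigma_t^\psi(y)$ is a unimodular multiple of $v^*\sigma_t^\phi(x)v'$. Thus $E_A(qxq')=0$, where $q=vv^*$ and $q'=v'v'^*$ lie in $N_\phi$. It follows that $\|qxq'\|_\phi^2=\phi(x^*qxq')=0$. Take suprema over $v$ and $v'$. ∎

## 5. Free products with respect to states that are not almost periodic.

Return to (1), and suppose that $M_0$ is a free Araki–Woods factor $N$. We apply §4 to the state $\phi_0$, with $\mathcal K=L^2(M,\phi)$.

The algebra $\tilde A_\iota=(A_\iota1_0\cup L_{\phi_0})''$ is the continuous core of $A_\iota1_0$, so it is injective. Extend the trace preserving expectation $\tilde N\to\tilde A_\iota$ to a conditional expectation $\Theta_\iota:B(\mathcal H)\to\tilde A_\iota$. Fix a projection $p_0\in L_{\phi_0}$ of trace one, and put

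$$\omega_\iota=\mathrm{Tr}\big(p_0\Theta_\iota(\cdot)\big).$$

If $q\leq1_0-z$ is a projection in $M_\phi$, then $\omega_\iota(q\cdot q)$ is $q$-admissible. More generally, let $v$ be a homogeneous partial isometry with $vv^*\le1_0-z$. Then $\omega_\iota(v^*\cdot v)$ is a multiple of a $vv^*$-admissible functional, because $vp_0=p_1v$ for a translate $p_1$ of $p_0$.

Let $f_\iota$ be the unit of the diffuse summand of $A_\iota$. Then $f_\iota\le1_0$. All normal states on atomic algebras are almost periodic, so $f_\iota\neq0$ whenever $\phi_\iota$ is not. If $\phi_\iota$ is ergodic, then $f_\iota=1$.

Write $\mathcal K=L^2(A_\iota)\otimes\mathcal K_\iota$ as usual. Here $\mathcal K_\iota$ is spanned by the vacuum and the reduced words whose first letter is not from $A_\iota$.

**Lemma 5.1.** *We have $\omega_\iota'(f_\iota Tf_\iota)\le\omega'_\iota(T)$ for $T\geq0$. If $k$ is a finite rank projection on $L^2(A_\iota)$, then $\omega_\iota'(f_\iota(k\otimes1)f_\iota)=0$.*

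*Proof.* By Proposition 4.3, $\Theta_\iota'$ is $A_\iota$-bimodular and $\omega_\iota'=\mathrm{Tr}(p_0\Theta_\iota'(\cdot))$. The first assertion follows because $f_\iota$ is central in $\tilde A_\iota$.

The diffuse algebra $A_\iota f_\iota$ has a faithful normal state $\chi$ whose centralizer contains a Haar unitary $w$ (see Haagerup and Størmer [1990, Theorem 11.1]). The Cesàro averages of $w^nkw^{-n}$ tend to zero in norm. The same is therefore true of the averages of $w^nXw^{-n}$, where $X=\Theta'_\iota(f_\iota(k\otimes1)f_\iota)\geq0$.

In $\tilde A_\iota f_\iota$, the unitary $w$ commutes with the finite projections $p$ of $L_\chi$, and these increase to $f_\iota$. So $\mathrm{Tr}(pXp)=0$ for all such $p$, and $X=0$. ∎

*Proof of Theorem 3.* Number the algebras so that $\phi_1$ is not almost periodic, taking $\phi_1$ ergodic if any of the states is. Let $B$ be the free product of the other algebras. Let $\zeta$ be the GNS vector of $\omega_1'$.

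We first locate $z$. Choose $0\ne x\in A_1$ with $E_{A_1^{\rm ap}}(x)=0$. Since $D$ is almost periodic, $x=x1_0$, and Lemma 4.4 gives $zxz=0$.

A tensor product of unitary groups has no eigenvectors if one of its factors has none. Hence $M_\phi\subseteq W^*(A_1^{\rm ap}\cup B)$. This algebra is free from $A_1$ over $A_1^{\rm ap}$. With $b=E_{A_1}(z)$ we therefore have $0=E_{A_1}(zxz)=bxb$. Taking the support of $b$, we find:

$$z\le q_1\quad\text{for some projection }q_1\ne1\text{ in }(A_1)_{\phi_1}.\tag{11}$$

**Case I: no state is ergodic.** We may take $q_1\neq0$ in (11). Choose a projection $p\ne0,1$ in $B_\phi$, and put $C=W^*(q_1)$.

The algebra generated by the two free projections $p,q_1$ has a nonzero diffuse summand $L^\infty[0,1]\otimes M_2(\mathbf C)$ (Dykema [1993, Theorem 1.1]). Its unit $r$ satisfies $r\le1_0$, and $E_C(r)$ is invertible. Since $z\le q_1$ and $z$ commutes with $p$, we have

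$$z\le q_1\wedge p+q_1\wedge(1-p).$$

Thus $r\le1_0-z$.

Let $s$ be the projection onto $(L^2(A_1)\ominus C)\otimes\mathcal K_1$. It commutes with $C$. Inspection of reduced words gives

$$sys=E_C(y)s\qquad(y\in W^*(p,q_1)).$$

Given $\epsilon>0$, partition $r$ in $W^*(p,q_1)$ into projections $r_k$ so small that $\|E_C(r_k)\|\le\epsilon$. Then $r_ksr_k\le\epsilon r_k$, and

$$\phi(r\Lambda'(s)r)=\sum_k\phi(\Lambda'(r_ksr_k))\le\epsilon.$$

So $r\Lambda'(s)r=0$, and (10) gives $\omega_1'(rsr)=0$. But Lemma 5.1 gives $sf_1\zeta=f_1\zeta\neq0$, and hence

$$\omega_1'(rsr)\ge\|srf_1\zeta\|^2=\|E_C(r)f_1\zeta\|^2>0.$$

This contradiction shows that Case I cannot occur.

In the remaining cases $\phi_1$ is ergodic. Then $f_1=1$, so $M=M_0$, and (11) gives $z=0$. Let $s_\iota$ be the projection onto the reduced words whose first letter is from $A_\iota$.

**Case II: all states are ergodic.** By Lemma 5.1, $\omega_\iota'(s_\iota)=1$, so $E_{\omega'_\iota}(s_\iota)=1$. Inequality (9) gives $\phi(\Lambda'(s_\iota))\ge\frac12$ for every $\iota$. The $s_\iota$ are orthogonal, so $|I|=2$. This is an excluded case.

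**Case III: $\phi_1$ is ergodic and another state, $\phi_2$, is not.** Choose a projection $p\neq0,1$ in $(A_2)_{\phi_2}$. Put

$$p_1=p,\qquad p_2=1-p,\qquad\alpha_k=\phi(p_k),\qquad s=s_1.$$

Then $s\zeta=\zeta$, and $sys=\phi(y)s$ for $y\in B$. In particular, $t_k=\alpha_k^{-1}p_ksp_k$ is a projection under $p_k$.

Take $y=\alpha_1^{-1}p_1+\alpha_2^{-1}p_2$ and $T=ysy$. Since $\phi(y)=2$, we have $T\zeta=2y\zeta$, and so $E_{\omega_1'}(T)=2y$. Inequality (9) reads $\phi(y^2)\le\phi(y^3\Lambda'(s))$, that is,

$$\sum_{k=1}^2\alpha_k^{-1}\le\sum_{k=1}^2\alpha_k^{-2}\,\phi(\Lambda'(t_k)).$$

Since $\Lambda'(t_k)\le p_k$, this forces $\Lambda'(t_k)=p_k$ for both $k$. The projection $t=1-t_1-t_2$ therefore has $\Lambda'(t)=0$. By (10), $\omega'(t)=0$ for every admissible $\omega$. Note that the range of $1-t$ is $W^*(p)s\mathcal K$.

Let $v\in B$ be a homogeneous partial isometry, and let $v_0=v-E_{W^*(p)}(v)$. Then $tvs=v_0s$, so

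$$0=\omega_1'(v^*tv)=\|v_0s\zeta\|^2=\|v_0\|_\phi^2.$$

Hence $B^{\rm ap}=W^*(p)$.

Now let $\iota\ne1$. In the decomposition $\mathcal K=L^2(A_\iota)\otimes\mathcal K_\iota$ we have $1-t\le k\otimes1$. Here $k$ is the projection onto $W^*(p)$ if $\iota=2$, and onto $\mathbf C1$ otherwise. Lemma 5.1 gives

$$0=\omega'_\iota(t)\ge\omega_\iota'(f_\iota tf_\iota)=\phi(f_\iota).$$

So every $A_\iota$ with $\iota\neq1$ is atomic, and $B=B^{\rm ap}=W^*(p)$. Thus $|I|=2$ and $A_2=\mathbf C\oplus\mathbf C$, which is the other excluded case. ∎

## 6. Questions.

**Question 6.1.** Does Theorem 3 hold in the excluded case? For instance, can the free product of two injective factors with ergodic states be a free Araki–Woods factor? Under such an isomorphism, the bounds in Case II would both be equalities, so (9) alone gives no contradiction.

**Question 6.2.** How are the factors of Theorem 3 classified among themselves? For an ergodic state $\chi$, does $(R_\infty,\chi)^{*n}$ determine $n$ and the conjugacy class of $\chi$?
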